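\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\HH}{\operatorname{HH}\nolimits}
\newcommand{\repdim}{\operatorname{repdim}\nolimits}
\newcommand{\stmod}{\operatorname{\underline{mod}}\nolimits}
\newcommand{\LL}{\operatorname{LL}\nolimits}
\newcommand{\tr}{\operatorname{tr}\nolimits}
\newcommand{\sgn}{\operatorname{sgn}\nolimits}
\newcommand{\Char}{\operatorname{char}\nolimits}
\newcommand{\Db}{\operatorname{D^b}\nolimits}
\newcommand{\Dsg}{\operatorname{D_{sg}}\nolimits}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Z}{\mathbb{Z}}

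\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Representation dimension twice the complexity]{Quantum complete intersections whose representation dimension is twice the complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quantum complete intersection on $c$ generators has representation dimension $2c$ whenever the reciprocals of its exponents sum to at most $1/2$. In particular, the modular group algebra of $(\Z/p)^r$ has representation dimension $2r$ for $p \ge 2r$. We also show that a $p$-block whose defect groups have $p$-rank $r$ has Loewy length at least $1+2r(1-1/p)$, which is optimal for $p>2r$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Varieties for modules measure the size of a module category. For an elementary abelian $p$-group, Avrunin and Scott identified the rank variety of a module with its support variety in \cite{AvruninScott}. For a class of quantum complete intersections, Bergh and Erdmann showed in \cite{BerghErdmann1} that a power map takes the former onto the latter. In both settings the varieties live in affine $c$-space, where $c$ is the number of generators of the algebra, and $c$ is also the largest complexity of a module.

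An older measure of size is Auslander's representation dimension \cite{Auslander}, and varieties have been the main source of lower bounds for it. Rouquier proved in \cite{Rouquier1} that an exterior algebra on $c$ generators has representation dimension $c+1$, which settles the case of elementary abelian $2$-groups. Oppermann obtained the lower bound $c+1$ for elementary abelian $p$-groups of rank $c$ in \cite{Oppermann1}. This confirmed Benson's conjecture that the Loewy length of a block exceeds the $p$-rank of its defect groups. For a selfinjective algebra with finitely generated cohomology, the representation dimension always exceeds the dimensions of the support varieties (see \cite{Bergh} and \cite{BIKO}). For quantum complete intersections at roots of unity, Bergh and Oppermann arrived in \cite{BerghOppermann1} and \cite{BerghOppermann2} at the estimate
$$c+1 \le \repdim A \le 2c,$$
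and Bergh and Erdmann found bounds of the same shape for Hecke algebras and symmetric groups in \cite{BerghErdmann2}. The lower bound is attained by the exterior algebras and, by \cite{HolmHu}, by $k[x,y]/(x^2,y^n)$. To our knowledge, it has not been improved for any quantum complete intersection, and the true value has not been found for any noncyclic abelian $p$-group with $p$ odd.

We show that, unless the exponents are small, it is the \emph{upper} bound that is attained. If $A$ is a quantum complete intersection with arbitrary commutators and with exponents $a_1, \dots, a_c$, then
$$\frac{1}{a_1} + \cdots + \frac{1}{a_c} \le \frac12 \quad \Longrightarrow \quad \repdim A = 2c.$$
For $c \ge 2$, the constant $1/2$ cannot be increased. At roots of unity, the stable module category then has dimension $2c-2$, twice that of the projective space which carries the varieties. These statements are part of Theorem \ref{mainthm}, which gives a lower bound for all exponents. If every exponent equals $a$, the bound is $2c+1- \lceil 2c/a \rceil$. When the sum of the reciprocals exceeds $1/2$, we do not determine the exact value in general.

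As applications, we find the representation dimension of $(\Z/p)^r$ for $p \ge 2r$, and we close the gap in \cite{BerghErdmann2} in the corresponding range. We also strengthen Oppermann's bound $r+1$ for the Loewy length of a block to $1+2r(1-1/p)$. For $p>2r$ this gives $2r+1$, which is the true minimum.

The proof joins two known ways of producing ghost maps. One is Oppermann's use of lattices in \cite{Oppermann1} and \cite{Oppermann2}; our lattices are weighted versions of his families of truncated lines. The other is the use of Koszul objects in \cite{Bergh} and \cite{BIKO}. Each yields $c-1$ ghost maps, and the new point is that all $2c-2$ can be composed without giving zero. We detect the composite on hypersurfaces, following Avramov's form of rank varieties \cite{Avramov}, by means of a trace. The threshold $1/2$ was suggested by Orlov's theorem \cite{Orlov} for the double cover $w^2 = \sum x_i^{a_i}$; see \cite{BFK} for related work on the dimensions of categories attached to Fermat hypersurfaces. Neither of these two papers is used in the proofs.

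\section{Dimensions}\label{sec2}

We work over an algebraically closed field $k$, and unadorned tensor products are over $k$. Modules are finitely generated left modules unless the context indicates otherwise. This section collects the definitions and the known results that we need.

The \emph{representation dimension} $\repdim \Lambda$ of a finite dimensional algebra $\Lambda$ is the least global dimension of $\End_{\Lambda}(M)$, where $M$ ranges over the modules that are both generators and cogenerators. We write $\LL(\Lambda)$ for the Loewy length of $\Lambda$.

Let $G$ be an object of a triangulated category $\cT$. Put $\langle G \rangle_0 = 0$, and let $\langle G \rangle_1$ consist of the direct summands of finite sums of shifts of $G$. For $t \ge 2$, let $\langle G \rangle_t$ consist of the direct summands of objects $X$ that fit in a triangle $X' \to X \to X'' \to X'[1]$ with $X' \in \langle G \rangle_{t-1}$ and $X'' \in \langle G \rangle_1$. Following \cite{Rouquier2}, the \emph{dimension} of $\cT$ is
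$$\dim \cT \stackrel{\text{def}}{=} \inf \{ t \ge 0 \mid \cT = \langle G \rangle_{t+1} \text{ for some } G \}.$$
If $\Lambda$ is selfinjective and not semisimple, then by \cite{Rouquier1} and \cite{Auslander} its stable module category satisfies
\begin{equation}\label{inequalities}
\dim \stmod \Lambda + 2 \le \repdim \Lambda \le \LL(\Lambda).
\end{equation}

Lower bounds come from the \emph{ghost lemma} (cf.\ \cite{Rouquier2}). Suppose that $F_0 \to F_1 \to \cdots \to F_t$ are natural transformations of contravariant cohomological functors on $\cT$, each of which vanishes on all shifts of $G$. Then their composite vanishes on $\langle G \rangle_t$. Indeed, take a triangle as above and an element of $F_0(X)$. By induction, its image in $F_{t-1}(X)$ maps to zero in $F_{t-1}(X')$. That image therefore comes from $F_{t-1}(X'')$, on which the last transformation vanishes.

If a triangle functor $\cT \to \cT'$ reaches every object up to direct summands, then $\dim \cT' \le \dim \cT$. We use this mostly in the following situation (cf.\ \cite{Linckelmann}). Call a homomorphism $\Gamma \to \Lambda$ of selfinjective algebras \emph{split} if $\Lambda$ is projective as a left $\Gamma$-module and has $\Gamma$ as a direct summand as a $\Gamma$-bimodule. Restriction then gives a triangle functor between the stable categories, and every $\Gamma$-module $X$ is a summand of $\Lambda \otimes_{\Gamma} X$. Hence
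\begin{equation}\label{split}
\dim \stmod \Gamma \le \dim \stmod \Lambda \quad \text{if } \Gamma \to \Lambda \text{ is split.}
\end{equation}

Next, let $\ba = (a_1, \dots, a_c)$ be a sequence of $c \ge 1$ integers $a_i \ge 2$, and let $\bq = (q_{ij})$ be a $c \times c$ matrix over $k$ with $q_{ii}=1$ and $q_{ij}q_{ji}=1$. The \emph{quantum complete intersection} with exponents $a_i$ and commutators $q_{ij}$ is the selfinjective algebra
$$A_{\bq}^{\ba} \stackrel{\text{def}}{=} k \langle x_1, \dots, x_c \rangle / (x_i^{a_i}, \; x_ix_j - q_{ij}x_jx_i).$$
When every $q_{ij}$ is $1$, we write $A^{\ba}$. By \cite{BerghOppermann1},
\begin{equation}\label{upper}
\repdim A_{\bq}^{\ba} \le 2c \quad \text{for all } \ba \text{ and } \bq.
\end{equation}

Our lower bound involves an integer attached to $\ba$. For $J \subseteq \{ 1, \dots, c \}$, put $\sigma(J) = \sum_{i \in J} 1/a_i$, and define
$$\delta(\ba) \stackrel{\text{def}}{=} \min \sum_{j=1}^m \lceil 2 \sigma(J_j) \rceil.$$
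The minimum is taken over all partitions of $\{ 1, \dots, c \}$ into nonempty sets $J_1, \dots, J_m$ with $\sigma(J_j) \le 1$. The partition into singletons shows that $\delta(\ba) \le c$, and $\delta(\ba) = 1$ precisely when $\sum 1/a_i \le 1/2$. If every $a_i$ equals $a$, then $\delta(\ba) = \lceil 2c/a \rceil$. Namely, no partition gives less, and this value is reached by taking $\lfloor c/a \rfloor$ sets of size $a$ and at most one smaller set.

Finally, we recall the cohomology operators of a commutative complete intersection. Let $S = k[[x_1, \dots, x_n]]$, with maximal ideal $\m$, let $f_1, \dots, f_c \in \m^2$ be a regular sequence with $c \ge 1$, and put $R = S/(f_1, \dots, f_c)$. The singularity category $\Dsg(R)$ is the quotient of the bounded derived category $\Db(R)$ by the perfect complexes. When $n=c$, it is equivalent to $\stmod R$ by \cite{Rickard1}. For complexes $X$ and $Y$, write $\Ext_R^*(X,Y)$ for the direct sum of the groups $\Hom(X,Y[i])$ in the derived category. Let
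$$H = k[\chi_1, \dots, \chi_c], \qquad |\chi_i| = 2,$$
be the ring of operators defined by $f_1, \dots, f_c$. We regard $H$ as the coordinate ring of $k^c$. For a nonzero point $\mu \in k^c$, put $f_{\mu} = \sum \mu_i f_i$ and $Q_{\mu} = S/(f_{\mu})$. The hypersurface $Q_{\mu}$ has a single operator $\chi$, and for an $R$-module $M$, restriction gives a ring homomorphism
$$\rho_{\mu} \colon \Ext_R^*(M,M) \to \Ext_{Q_{\mu}}^*(M,M).$$
The following facts can be found in \cite{Gulliksen}, \cite{Eisenbud1}, \cite{Avramov}, \cite{AvramovSun} and \cite{AvramovIyengar}.
\begin{enumerate}
\item[(C1)] The groups $\Ext_R^*(X,Y)$ are graded $H$-modules, and composition is $H$-bilinear.
\item[(C2)] For $X \in \Db(R)$ and $M$ of finite length, the $H$-module $\Ext_R^*(X,M)$ is finitely generated.
\item[(C3)] The equality $\rho_{\mu}(\chi_i \alpha) = \mu_i \chi \rho_{\mu}(\alpha)$ holds for all $\alpha \in \Ext_R^*(M,M)$.
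\item[(C4)] For $i \ge n$, multiplication by $\chi$ is injective on $\Ext_{Q_{\mu}}^i(M,M)$.
\end{enumerate}
The last of these follows from the exact change of rings sequence
$$\Ext_S^{i+1}(M,M) \to \Ext_{Q_{\mu}}^i(M,M) \xrightarrow{\chi} \Ext_{Q_{\mu}}^{i+2}(M,M),$$
since $S$ has global dimension $n$.

\section{The representation dimension}\label{sec3}

Let $R = S/(f_1, \dots, f_c)$ be as above, and let $P = k[z_1, \dots, z_d]$ be a polynomial ring with $d \ge 0$. By a \emph{lattice} with $d$ parameters we mean an $R \otimes P$-module $\cM$ which is free of finite rank over $P$ and annihilated by a power of $\m$. Its fibre at $\lambda \in k^d$ is the finite length $R$-module
$$M_{\lambda} = \cM / (z_1 - \lambda_1, \dots, z_d - \lambda_d) \cM.$$
Let $\ia_i \subseteq P$ be the ideal generated by $(z_i - \lambda_i)^2$ and the elements $z_j - \lambda_j$ with $j \neq i$. The exact sequence
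$$0 \to M_{\lambda} \xrightarrow{z_i - \lambda_i} \cM / \ia_i \cM \to M_{\lambda} \to 0$$
defines a class $\kappa_i \in \Ext_R^1(M_{\lambda},M_{\lambda})$. We denote the product $\kappa_1 \cdots \kappa_d$ by $\kappa(\lambda)$; for $d=0$ this is the identity map. Our first step, which goes back to Oppermann, is that the $\kappa_i$ are ghost maps at a general point.

\begin{lemma}\label{generic}
Let $\cM$ be a lattice with $d$ parameters, and let $G \in \Db(R)$. Then there is a point $\lambda \in k^d$ such that each $\kappa_i$ induces the zero map on $\Ext_R^*(G,M_{\lambda})$.
\end{lemma}

\begin{proof}
The submodules $\m^j \cM$ form a finite filtration of $\cM$. Each subquotient $W$ is a finitely generated $P$-module annihilated by $\m$, so $\Ext_R^*(G,W) \simeq \Ext_R^*(G,k) \otimes W$. By (C2), it follows that $E = \Ext_R^*(G,\cM)$ is finitely generated over $H \otimes P$. Generic freeness \cite[Theorem 14.4]{Eisenbud2} gives a nonzero $g \in P$ such that the localization $E_g = \Ext_R^*(G,\cM_g)$ is free over $P_g$.

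Choose $\lambda$ with $g(\lambda) \neq 0$, and put $I_j = (z_1 - \lambda_1, \dots, z_j - \lambda_j)$. The element $z_j - \lambda_j$ acts injectively on both $\cM_g / I_{j-1}\cM_g$ and $E_g / I_{j-1}E_g$. By induction on $j$, the long exact sequences show that the natural map
$$E_g / I_j E_g \to \Ext_R^*(G, \cM_g / I_j \cM_g)$$
is bijective. In particular, $E_g \to \Ext_R^*(G,M_{\lambda})$ is surjective. As $g$ is invertible modulo $\ia_i$, this map factors through $\Ext_R^*(G, \cM / \ia_i \cM)$. The connecting map of the sequence defining $\kappa_i$ is therefore zero.
\end{proof}

The next result shows how the parameters of a lattice and the dimension of a variety add up. The variety that matters is that of the single class $\kappa(\lambda)$.

\begin{proposition}\label{addition}
Let $\cM$ be a lattice with $d$ parameters, and let $e \ge 1$. Suppose that for every $\lambda \in k^d$ there is an $e$-dimensional subspace $L \subseteq k^c$ such that
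$$\chi^t \rho_{\mu}(\kappa(\lambda)) \neq 0 \quad \text{for all nonzero } \mu \in L \text{ and all } t \ge 0.$$
Then $\dim \Dsg(R) \ge d+e-1$.
\end{proposition}

\begin{proof}
Given $G \in \Db(R)$, we must find an object of $\Dsg(R)$ outside $\langle G \rangle_{d+e-1}$. Choose $\lambda$ as in Lemma \ref{generic}, let $L$ be the corresponding subspace, and write $M = M_{\lambda}$ and $\kappa = \kappa(\lambda)$.

Let $H' \subseteq H$ be the polynomial subring generated by $e$ linear forms whose restrictions to $L$ are independent. By (C2) and generic freeness, there is a nonzero $h \in H'$ such that $\Ext_R^*(G,M)_h$ and $\Ext_R^*(M,M)_h$ are free over $H'_h$. Choose a nonzero point $\mu \in L$ with $h(\mu) \neq 0$. Let $y_1, \dots, y_{e-1}$ be a basis for the linear forms in $H'$ that vanish at $\mu$, and let $\p$ be the prime ideal of $H'$ that they generate. Forgetting the grading, put
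$$[X,Y] = \Ext_R^*(X,Y) \otimes_{H'} H'_{\p}.$$
Since $h \notin \p$, both $[G,M]$ and $[M,M]$ are free over $H'_{\p}$. If $X$ is perfect and $Y \in \Db(R)$, then $\Ext_R^*(X,Y)$ is bounded. A linear form in $H' \setminus \p$ then acts nilpotently on it, and so $[X,Y]=0$. Hence $[-,Y]$ is a cohomological functor on $\Dsg(R)$, and morphisms in the variable $Y$ give natural transformations.

We claim that
\begin{equation}\label{survives}
\kappa \notin \p [M,M].
\end{equation}
Otherwise $u \kappa \in \p \Ext_R^*(M,M)$ for some $u \in H' \setminus \p$. This submodule is graded and $\kappa$ is homogeneous, so we may take $u$ to be a homogeneous polynomial, say of degree $t$. Then $u(\mu) \neq 0$. By (C3), the map $\rho_{\mu}$ annihilates $\p \Ext_R^*(M,M)$, and therefore
$$0 = \rho_{\mu}(u \kappa) = u(\mu) \chi^t \rho_{\mu}(\kappa).$$
This contradicts the hypothesis, and proves the claim.

Now put $K_0 = M$, and for $1 \le j \le e-1$ choose a triangle
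$$K_j \xrightarrow{\pi_j} K_{j-1} \xrightarrow{y_j} K_{j-1}[2] \to K_j[1]$$
in $\Db(R)$. We show by induction on $j$ that there are isomorphisms of $H'_{\p}$-modules
\begin{eqnarray*}
[G,M] / (y_1, \dots, y_j)[G,M] & \simeq & [G,K_j], \\
{[M,M]} / (y_1, \dots, y_j)[M,M] & \simeq & [K_j,M],
\end{eqnarray*}
the second given by composition with $\pi_1 \cdots \pi_j$. Assume this for $j-1$. Then $[G,K_{j-1}]$ and $[K_{j-1},M]$ are free over $H'_{\p} / (y_1, \dots, y_{j-1})$, so $y_j$ acts injectively on both. By (C1), the middle map of the triangle induces multiplication by $y_j$ on each of them. The two long exact sequences now give the isomorphisms for $j$. They also show that $\pi_j$ induces the zero map $[G,K_j] \to [G,K_{j-1}]$.

Consider the composite
$$K_{e-1} \xrightarrow{\pi_{e-1}} \cdots \xrightarrow{\pi_1} M \xrightarrow{\kappa_d} M[1] \to \cdots \xrightarrow{\kappa_1} M[d].$$
It has $d+e-1$ factors, each of which induces zero on $[G,-]$. By \eqref{survives} and the second isomorphism above, it is nonzero in $[K_{e-1},M]$. The natural transformation $[-,K_{e-1}] \to [-,M[d]]$ which it defines thus does not annihilate the identity of $K_{e-1}$. By the ghost lemma, $K_{e-1}$ does not belong to $\langle G \rangle_{d+e-1}$ in $\Dsg(R)$.
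\end{proof}

By (C4), the hypothesis of the proposition holds as soon as $\rho_{\mu}(\kappa(\lambda))$ divides a nonzero class of degree $n$. Such classes can be recognized by a trace, an explicit form of the trace in Serre duality. Let $\xi$ be a self-extension of a finite dimensional $k[x_1, \dots, x_n]$-module $M$. A $k$-linear splitting identifies the middle term with $M \oplus M$, and a polynomial $b$ then acts by a matrix
$$\begin{pmatrix} b & \xi(b) \\ 0 & b \end{pmatrix}$$
with $\xi(b) \in \End_k(M)$.

\begin{lemma}\label{trace}
Let $\xi_1, \dots, \xi_n$ be self-extensions of a finite dimensional $k[x_1, \dots, x_n]$-module $M$. If
$$\sum_{\tau \in S_n} \sgn(\tau) \tr \left ( \xi_1(x_{\tau(1)}) \cdots \xi_n(x_{\tau(n)}) \right ) \neq 0,$$
then the Yoneda product $\xi_1 \cdots \xi_n$ is nonzero.
\end{lemma}

\begin{proof}
The $\Ext$-algebra of $M$ is the Hochschild cohomology of the polynomial ring with coefficients in $\End_k(M)$. Up to sign, the product is represented by the cocycle $(b_1, \dots, b_n) \mapsto \xi_1(b_1) \cdots \xi_n(b_n)$. It is thus enough to show that the functional
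$$\varphi \mapsto \sum_{\tau \in S_n} \sgn(\tau) \tr \varphi(x_{\tau(1)}, \dots, x_{\tau(n)})$$
vanishes on coboundaries. The coboundary of a cochain $\psi$ takes $(b_1, \dots, b_n)$ to
$$b_1 \psi(b_2, \dots, b_n) + \sum_{i=1}^{n-1} (-1)^i \psi(\dots, b_ib_{i+1}, \dots) + (-1)^n \psi(b_1, \dots, b_{n-1}) b_n.$$
In the sum over $\tau$, the middle terms cancel in pairs because the $x_i$ commute. The first and last terms cancel each other, because the trace is symmetric and an $n$-cycle has sign $(-1)^{n-1}$.
\end{proof}

We now construct the lattices. Let $J_1, \dots, J_m$ be a partition of $\{ 1, \dots, n \}$, and let $w_1, \dots, w_n$ be positive integers. Suppose that each part contains an index $i$ for which $w_i$ is nonzero in $k$. After renumbering the variables, we may assume that $j \in J_j$ and that $w_j$ is nonzero in $k$, for $1 \le j \le m$. Put
$$N_j = \sum_{i \in J_j} w_i, \qquad I = (s_1^{N_1}, \dots, s_m^{N_m}) \subseteq k[[s_1, \dots, s_m]].$$
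Given $\lambda = (\lambda_{m+1}, \dots, \lambda_n) \in k^{n-m}$, set $\lambda_1 = \cdots = \lambda_m = 1$ and define
$$\phi_{\lambda} \colon S \to k[[s_1, \dots, s_m]], \qquad x_i \mapsto \lambda_i s_j^{w_i} \quad \text{for } i \in J_j.$$
Assume that
\begin{equation}\label{killed}
\phi_{\lambda}(f_l) \in I \quad \text{for all } \lambda \text{ and all } 1 \le l \le c.
\end{equation}
Then $M_{\lambda} = k[[s_1, \dots, s_m]]/I$ is an $R$-module via $\phi_{\lambda}$. Replacing $\lambda_{m+1}, \dots, \lambda_n$ by indeterminates $z_{m+1}, \dots, z_n$ yields a lattice with $n-m$ parameters and with these fibres. We number its classes accordingly, so that $\kappa(\lambda) = \kappa_{m+1} \cdots \kappa_n$.

\begin{lemma}\label{curves}
Let $\lambda \in k^{n-m}$, and let $\mu \in k^c$ be a nonzero point with $\phi_{\lambda}(f_{\mu}) \in I^2$. Then $\chi^t \rho_{\mu}(\kappa(\lambda)) \neq 0$ for all $t \ge 0$.
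\end{lemma}

\begin{proof}
For $1 \le j \le m$, let $I_j$ be the ideal obtained from $I$ by replacing the generator $s_j^{N_j}$ with its square. It contains $I^2$, so
$$\theta_j \colon \quad 0 \to M_{\lambda} \xrightarrow{s_j^{N_j}} k[[s_1, \dots, s_m]]/I_j \to M_{\lambda} \to 0$$
is an exact sequence of $Q_{\mu}$-modules. The class
$$\alpha = \theta_1 \cdots \theta_m \, \rho_{\mu}(\kappa_{m+1} \cdots \kappa_n)$$
has degree $n$. If it is nonzero, then (C4) gives $\chi^t \alpha \neq 0$ for all $t$, and the lemma follows from (C1) for $Q_{\mu}$. We show that $\alpha$ is nonzero by restricting it to $k[x_1, \dots, x_n]$ and applying Lemma \ref{trace}, with the splittings given by the monomials in $s_1, \dots, s_m$.

Let $i > m$, with $i \in J_j$. Then $\kappa_i(x_i)$ is multiplication by $s_j^{w_i}$, and $\kappa_i(x_l) = 0$ for $l \neq i$. Next, let $j,l \le m$. Then $\theta_j(x_l) = 0$ for $l \neq j$, since $x_l$ acts as a power of $s_l$. The map $\theta_j(x_j)$ acts only on the $j$th factor of $M_{\lambda} = \bigotimes_j k[s_j]/(s_j^{N_j})$, where it is given by
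$$T_j(s_j^b) = \left \{ \begin{array}{ll}
s_j^{b+w_j-N_j} & \text{if } N_j - w_j \le b < N_j \\
0 & \text{if } 0 \le b < N_j - w_j.
\end{array} \right.$$
Thus only the identity permutation contributes to the sum in Lemma \ref{trace}, and the sum equals
$$\prod_{j=1}^m \tr \left ( T_j \circ s_j^{N_j-w_j} \right ),$$
the $j$th trace being taken on $k[s_j]/(s_j^{N_j})$. The operator $T_j \circ s_j^{N_j-w_j}$ fixes $s_j^b$ for $b < w_j$, and annihilates the other monomials. The product is therefore $w_1 \cdots w_m$, which is nonzero in $k$.
\end{proof}

This gives the lower bounds in the commutative case. Part (2) is not needed later. We record it because it improves the bound $c-1$ of \cite{BIKO} for every complete intersection of this form whose equations have high order.

\begin{proposition}\label{commutative}
\emph{(1)} For every $\ba = (a_1, \dots, a_c)$, the inequality $\dim \stmod A^{\ba} \ge 2c-1-\delta(\ba)$ holds.

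\emph{(2)} If $f_1, \dots, f_c \in \m^{2n}$, then $\dim \Dsg(R) \ge n+c-2$.
\end{proposition}

\begin{proof}
(1) Take $n=c$ and $f_i = x_i^{a_i}$, so that $R = A^{\ba}$. Let $J_1, \dots, J_m$ be a partition realizing $\delta(\ba)$, and let $b$ be the number of parts with $\sigma(J_j) > 1/2$. Then $\delta(\ba) = m+b$. Each of these $b$ parts has at least two elements, so $b<c$.

Let $D_j$ be the least common multiple of the $a_i$ with $i \in J_j$, and put $w_i = D_j/a_i$ for $i \in J_j$. The weights in one part have greatest common divisor $1$, so one of them is nonzero in $k$, and the construction above applies. We have $N_j = D_j \sigma(J_j) \le D_j$ and $\phi_{\lambda}(f_i) = \lambda_i^{a_i} s_j^{D_j}$ for $i \in J_j$. Hence \eqref{killed} holds, and
$$\phi_{\lambda}(f_{\mu}) = \sum_{j=1}^m \Bigl ( \sum_{i \in J_j} \mu_i \lambda_i^{a_i} \Bigr ) s_j^{D_j}.$$
If $\sigma(J_j) \le 1/2$, then $D_j \ge 2N_j$, and the $j$th term lies in $I^2$. For fixed $\lambda$, let $L$ be the set of all $\mu$ for which the coefficients of the other $b$ terms vanish. These are $b$ nonzero linear equations in disjoint sets of variables, so $\dim L = c-b \ge 1$. By Lemma \ref{curves}, Proposition \ref{addition} applies with $d = c-m$ and $e = c-b$. It gives the lower bound $2c-1-m-b$.

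(2) Take one part and all weights equal to $1$. Then $I = (s_1^n)$, and $\phi_{\lambda}(\m^{2n}) \subseteq I^2$. Proposition \ref{addition} therefore applies with $d = n-1$ and $L = k^c$.
\end{proof}

It remains to introduce the commutators. Roots of unity can be removed by a semisimple extension, and arbitrary commutators can be specialized to roots of unity.

\begin{theorem}\label{mainthm}
Let $A = A_{\bq}^{\ba}$ be a quantum complete intersection on $c$ generators. Then
$$2c+1-\delta(\ba) \le \repdim A \le 2c.$$
If the commutators are roots of unity, then also
$$2c-1-\delta(\ba) \le \dim \stmod A \le 2c-2.$$
In particular, if $\sum 1/a_i \le 1/2$, then $\repdim A = 2c$, and at roots of unity $\dim \stmod A = 2c-2$.
\end{theorem}

\begin{proof}
The upper bounds follow from \eqref{upper} and \eqref{inequalities}.

Suppose first that the $q_{ij}$ are roots of unity. The least common multiple $\nu$ of their orders is nonzero in $k$. Let $C$ be the twisted group algebra of $(\Z/\nu)^c$ with generators $g_1, \dots, g_c$ and relations $g_i^{\nu} = 1$ and $g_ig_j = q_{ji}g_jg_i$. It is semisimple, so $A \otimes C$ is a product of matrix algebras over $A$, and $\dim \stmod (A \otimes C) = \dim \stmod A$.

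The elements $x_i \otimes g_i$ commute, and generate a subalgebra $\Gamma \simeq A^{\ba}$. Each $1 \otimes g_j$ normalizes $\Gamma$, and
$$A \otimes C = \bigoplus_{0 \le \gamma_1, \dots, \gamma_c < \nu} \Gamma \cdot (1 \otimes g_1^{\gamma_1} \cdots g_c^{\gamma_c})$$
is a decomposition into $\Gamma$-bimodules that are free of rank one on the left. Thus $\Gamma \to A \otimes C$ is split. By \eqref{split} and Proposition \ref{commutative},
$$\dim \stmod A \ge \dim \stmod A^{\ba} \ge 2c-1-\delta(\ba),$$
and \eqref{inequalities} gives the lower bound for $\repdim A$.

Now let $\bq$ be arbitrary, put $t = 2c-\delta(\ba)$, and suppose that $\repdim A \le t$. Then, for some integer $D$, the following statement holds over $k$:
\begin{quote}
there exist a commutation matrix $\bq$ and a $D$-dimensional $A_{\bq}^{\ba}$-module $M$, having $A_{\bq}^{\ba}$ as a direct summand, such that the endomorphism algebra $E$ of $M$ has global dimension at most $t$.
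\end{quote}
For fixed $\ba$, $D$ and $t$, this is a first order sentence in the language of fields. Indeed, $E$ is the centralizer of $c$ matrices of size $D$, and its simple modules have dimension at most $D^2$. Its global dimension is at most $t$ if and only if every $E$-module $X$ of dimension at most $D^2$ admits an exact sequence
$$0 \to P_t \to \cdots \to P_0 \to X \to 0$$
in which each $P_i$ is a direct summand of a free module of rank at most $D^{2(t+1)}$. All of this is expressed by polynomial equations and quantifiers over matrices of bounded size.

By the Lefschetz principle, a first order sentence that holds in an algebraically closed field holds in $\overline{\mathbb{F}}_p$ for some prime $p$. Every nonzero element of $\overline{\mathbb{F}}_p$ is a root of unity, so this contradicts the first part of the proof.
\end{proof}

For $c \ge 2$, the constant $1/2$ in the theorem cannot be increased. To see this, take $\ba = (2,a,\dots,a)$, for which $\sum 1/a_i$ tends to $1/2$ as $a$ grows. The algebra $k[x,y]/(x^2,y^a)$ has representation dimension $3$ by \cite{HolmHu}, and representation dimension is subadditive on tensor products by \cite{Xi}. Hence $\repdim A^{\ba} \le 3 + 2(c-2) = 2c-1$. For $a \ge 2(c-1)$ we have $\delta(\ba) = 2$, so the lower bound in the theorem is attained here too. It is also attained when all the exponents are $2$, for then it equals the Loewy length $c+1$.

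In characteristic $p$, the group algebra of an abelian $p$-group $\Z/a_1 \times \cdots \times \Z/a_c$ is $A^{\ba}$. For elementary abelian groups, the theorem reads as follows.

\begin{corollary}\label{elementary}
Let $\Char k = p$, and let $E = (\Z/p)^r$ with $r \ge 1$. Then
$$2r+1- \lceil 2r/p \rceil \le \repdim kE \le 2r.$$
If $p \ge 2r$, then $\repdim kE = 2r$ and $\dim \stmod kE = 2r-2$.
\end{corollary}

Next, let $B$ be a block of a finite group algebra in characteristic $p$, with defect group $D$. We use two standard facts (cf.\ \cite{Linckelmann}). The natural map $kD \to B$ is split, and every $B$-module $X$ is a direct summand of $B \otimes_{kD} X$. Since $B \otimes_{kD} -$ is exact and preserves projectives, they give $\dim \stmod B = \dim \stmod kD$.

\begin{corollary}\label{blocks}
Let $B$ be a $p$-block with defect group $D$, and let $E \simeq \Z/a_1 \times \cdots \times \Z/a_c$ be a subgroup of $D$, with $c \ge 1$ and all $a_i \ge 2$.

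\emph{(1)} The inequality $\repdim B \ge 2c+1-\delta(\ba)$ holds. If $D=E$ and $\sum 1/a_i \le 1/2$, then $\dim \stmod B = 2c-2$.

\emph{(2)} The Loewy length of $B$ satisfies
$$\LL(B) \ge 1 + 2 \sum_{i=1}^c \left ( 1 - \frac{1}{a_i} \right ).$$
In particular, if $D$ has $p$-rank $r$, then $\LL(B) \ge 2r+1- \lfloor 2r/p \rfloor$.
\end{corollary}

\begin{proof}
The inclusion $kE \to kD$ is split, hence so is $kE \to B$. Part (1) now follows from Theorem \ref{mainthm}, \eqref{split} and \eqref{inequalities}.

For (2), let $u$ be a positive common multiple of the $a_i$. The map $(kE)^{\otimes u} \to B^{\otimes u}$ is split. Its source is $A^{\ba'}$, where $\ba'$ consists of $u$ copies of each $a_i$. Dividing the copies of $a_i$ into $u/a_i$ sets of size $a_i$ shows that $\delta(\ba') \le \sum 2u/a_i$. Since $k$ is algebraically closed, $B^{\otimes u}$ has Loewy length $u(\LL(B)-1)+1$. Thus \eqref{inequalities}, \eqref{split} and Theorem \ref{mainthm} give
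$$u(\LL(B)-1)+1 \ge \dim \stmod A^{\ba'} + 2 \ge 2uc + 1 - \sum_{i=1}^c \frac{2u}{a_i}.$$
Subtract $1$ and divide by $u$.
\end{proof}

The last bound is optimal for $p=2$, where $k(\Z/2)^r$ has Loewy length $r+1$. It is also optimal for $p>2r$. Indeed, for odd $p$ the principal block of the symmetric group $S_p$ has Loewy length $3$, so the principal block of $(S_p)^r$ has Loewy length $2r+1$.

We end with the algebras of \cite{BerghErdmann2}. It is shown there that $\repdim kS_n \le 2 \lfloor n/p \rfloor$ when $\Char k = p$ and $p \le n < p^2$. It is also shown that the Hecke algebra satisfies $\repdim \cH_q(S_n) \le 2 \lfloor n/\ell \rfloor$ when $\Char k = 0$ and $q$ is a primitive $\ell$th root of unity with $2 \le \ell \le n$. Both bounds are attained in the following range.

\begin{corollary}\label{hecke}
\emph{(1)} If $\Char k = p$ and $1 \le \lfloor n/p \rfloor \le p/2$, then $\repdim kS_n = 2 \lfloor n/p \rfloor$.

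\emph{(2)} If $\Char k = 0$, the parameter $q$ is a primitive $\ell$th root of unity, and $1 \le \lfloor n/\ell \rfloor \le \ell/2$, then $\repdim \cH_q(S_n) = 2 \lfloor n/\ell \rfloor$.
\end{corollary}

\begin{proof}
(1) The hypothesis implies $p \le n < p^2$, so the upper bound applies. The group $S_n$ contains an elementary abelian $p$-subgroup of rank $\lfloor n/p \rfloor$, and the lower bound follows from Corollary \ref{elementary}, \eqref{split} and \eqref{inequalities}.

(2) Put $c = \lfloor n/\ell \rfloor$. The inclusion of the parabolic subalgebra $\cH_q(S_{\ell})^{\otimes c}$ in $\cH_q(S_n)$ is split. The algebra $\cH_q(S_{\ell})$ has a block $B$ which is a Brauer tree algebra with $\ell-1$ edges and no exceptional vertex (see \cite{Geck} and \cite{BerghErdmann2}). By \cite{Rickard1}, this block is derived equivalent to the Brauer tree algebra of a star with the same number of edges. The latter is the skew group algebra
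$$N = k[x]/(x^{\ell}) \rtimes \Z/(\ell-1),$$
where a generator of the group multiplies $x$ by a primitive $(\ell-1)$th root of unity. By \cite{Rickard2}, the algebras $B^{\otimes c}$ and $N^{\otimes c}$ are derived equivalent, and so by \cite{Rickard1} their stable categories are triangle equivalent. Finally, the inclusion of $A^{(\ell, \dots, \ell)}$ in $N^{\otimes c}$ is split. Since $c/\ell \le 1/2$, we obtain
$$\dim \stmod \cH_q(S_n) \ge \dim \stmod B^{\otimes c} \ge \dim \stmod A^{(\ell, \dots, \ell)} = 2c-2,$$
and \eqref{inequalities} completes the proof.
\end{proof}

\end{document}
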